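\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\claim}[1]{\medskip\noindent\textbf{Claim #1.}}

\title{\bf Recovering piecewise $C^{1,1}$ viscosity coefficients\\ for inverse Stokes problems from one boundary patch}
\author{Claude}
\date{Autonomous unpublished manuscript}

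\begin{document}
\maketitle

\begin{abstract}
We study the stationary Stokes system in a bounded Lipschitz domain of $\R^n$, $n\ge2$, with a viscosity that is of class $C^{1,1}$ on each cell of an unknown finite Lipschitz partition. We prove that the Cauchy data on an arbitrary nonempty open part of the boundary determine the viscosity. The proof continues a mixed Green's function up to the diagonal and bounds its singularity by a two-point Carleman estimate, whose weight is built from the distance function of a negatively curved metric.
\end{abstract}

\section{Introduction}

A fluid is usually accessible only through part of the wall that confines it. In suspensions and layered flows its viscosity also jumps across interfaces whose position is unknown. This paper shows that measurements on a small part of the wall still determine such a viscosity. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected Lipschitz domain. The velocity $u\in H^1(\Omega)^n$ and the pressure $p\in L^2(\Omega)$ satisfy
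\begin{equation}\label{stokes}
-\dive(\mu\D u)+\nabla p=0,\qquad \dive u=0\qquad\text{in }\Omega,
\end{equation}
where $\mu$ is the viscosity and $\D u=\frac12(\nabla u+\nabla u^{\top})$. The traction $t(u,p)=(\mu\D u-pI)\nu$ on $\pa\Omega$, with $\nu$ the outer normal, is defined by
\[
\langle t(u,p),\phi\rangle=\int_\Omega(\mu\D u:\D\phi-p\dive\phi)\,dx,\qquad \phi\in H^1(\Omega)^n .
\]
For a nonempty relatively open set $\Gamma\subset\pa\Omega$, the local Cauchy data set is
\[
\mathcal C_\mu^\Gamma:=\big\{(u|_{\pa\Omega},\,t(u,p)|_\Gamma):\ (u,p)\text{ solves \eqref{stokes}},\ \supp(u|_{\pa\Omega})\subset\Gamma\big\}.
\]
The additive constant in $p$ is left free. Hence equality of two local Dirichlet-to-Neumann maps, with any normalization of the pressure, implies equality of the corresponding sets.

We call $\mu$ \emph{admissible} if the following conditions hold:
\begin{itemize}
\item[i)] there are finitely many disjoint Lipschitz domains $D_k\subset\Omega$, called cells, with $\bigcup_k\overline{D_k}=\overline\Omega$;
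\item[ii)] each $\mu|_{D_k}$ is the restriction of a function in $C^{1,1}(\R^n)=W^{2,\infty}(\R^n)$;
\item[iii)] $\mu$ has a positive lower bound.
\end{itemize}
The cells are unknown and depend on $\mu$. They may be nested, have corners, and touch each other or $\pa\Omega$. The viscosity may or may not jump at a given point of an interface. Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge2$, let $\Gamma\subset\pa\Omega$ be nonempty and relatively open, and let $\mu_1,\mu_2$ be admissible. If $\mathcal C_{\mu_1}^\Gamma=\mathcal C_{\mu_2}^\Gamma$, then $\mu_1=\mu_2$ almost everywhere in $\Omega$.
\end{theorem}

\begin{corollary}\label{NS}
For $n=2,3$, Theorem \ref{main} also holds for the local Cauchy data sets of the Navier--Stokes system $-\dive(\mu\D u)+(u\cdot\nabla)u+\nabla p=0$, $\dive u=0$.
\end{corollary}

\begin{remark}
We do not know whether $C^{1,1}$ can be replaced by $C^{0,1}$ in ii). Our proof needs the two bounded derivatives in the pressure equation \eqref{red}. For the conductivity equation in three dimensions, uniqueness fails for bounded measurable coefficients \cite{OAnon}. We do not prove an analogue of this for \eqref{stokes}.
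\end{remark}

The model for such questions is Calder\'on's conductivity problem \cite{Cal}. Uniqueness from full data was proved in \cite{SU} for smooth coefficients and $n\ge3$, and in \cite{Isa} for an inclusion in a known background. Partial data were treated in \cite{KSU} under geometric conditions, and in \cite{IUY} for an arbitrary patch in the plane. Recently OpenAI \cite{OApatch} proved that an arbitrary patch determines a smooth metric, and hence a smooth conductivity, for $n\ge3$. See also \cite{OAconn} for unitary connections and \cite{CJLT} for Schr\"odinger potentials.

Much less is known for fluids. Heck, Li and Wang \cite{HLW} determined a $C^8$ viscosity in three dimensions from full data, given its value and first derivatives on the boundary. Li and Wang \cite{LW} extended this to the Navier--Stokes system. Smooth viscosities in the plane were determined from full data in \cite{IY,LUW}, and boundary determination was studied in \cite{Liu}. Our starting point is the theorem of Jia, Wu, Wu and Yang \cite{JWWY}. It concerns $n=3$ and $\Gamma=\pa\Omega$. The viscosity there is constant outside a $C^2$ inclusion $D\Subset\Omega$ with connected complement, is of class $C^8$ in $\overline D$, and jumps at every point of $\pa D$. Those authors remark that local data suffice in this class under further assumptions on the boundary data, or with a Robin condition. A constant viscosity in a Stokes--Darcy system is recovered from local data in \cite{JRQY}.

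Theorem \ref{main} contains the theorem of \cite{JWWY}. It removes the constant background, the connectedness and the jump condition, lowers $C^8$ to $C^{1,1}$, and holds for every patch in every dimension. To our knowledge it is new even for smooth viscosities with local data, and for $C^{1,1}$ viscosities with full data.

The outline of our local argument comes from \cite{OApatch}. One attaches an exterior cap and combines the two Green's functions into a mixed kernel. This kernel is continued by a cross theorem, a method with antecedents in \cite{Zer}, and is then used to transfer solutions of one equation to the other. The central estimate of \cite{OApatch} is an analysis by spherical harmonics on shrinking spheres, for smooth coefficients. We replace it by Lemma \ref{twopoint}, a Carleman estimate derived from a multiplier identity for the ultrahyperbolic operator $\Delta_x-\Delta_y$. It applies to any system with $|\Delta w|\le C|\nabla w|$, and this is what allows us to treat the coupling of velocity and pressure at low regularity. The multiplier resembles that of the interaction Morawetz inequality \cite{CKSTT}, and negative curvature absorbs first order terms much as in \cite{PS}. To cross interfaces we use monotonicity and localized potentials, following the idea of \cite{Geb,HU}. No inverse-problem result from these papers is used without proof.

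Section 2 collects local facts about the Stokes system and about the metrics that we use. Section 3 contains the lemmas on Green's functions and mixed kernels. Theorem \ref{main} and Corollary \ref{NS} are proved in Section 4.

\section{Preliminaries}

\subsection{Notations}
All functions are real valued. We write $\|\cdot\|_X$ for the norm of $L^2(X)$ and $B(x,s)$ for an open Euclidean ball. For a pair of points $(x,y)$ we put $r=|x-y|$. Positive constants $c,C$ may change from line to line.

A \emph{viscosity} is a bounded measurable function with a positive lower bound. It is \emph{regular} in an open set $O$ if it belongs to $W^{2,\infty}_{\rm loc}(O)$. For $w=(u,p)$ put
\[
L_\mu w:=\big(-\dive(\mu\D u)+\nabla p,\ -\dive u\big).
\]
This operator is formally symmetric. A \emph{$\mu$-solution} is a pair $w\in H^1_{\rm loc}\times L^2_{\rm loc}$ with $L_\mu w=0$. A pair $(a+Ax,c)$, with $a,A,c$ constant and $A^\top=-A$, is called \emph{rigid}. It is a $\mu$-solution for every $\mu$.

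\subsection{Local theory for the Stokes equations}

\begin{lemma}\label{reg}
If $\mu$ is regular in $O$, every $\mu$-solution $w=(u,p)$ in $O$ satisfies $w\in H^2_{\rm loc}$, $u\in C^{2,1/2}_{\rm loc}$, $p\in C^{1,1/2}_{\rm loc}$, and locally
\begin{equation}\label{ineq}
|\Delta w|\le C|\nabla w| .
\end{equation}
The constant, and the interior bounds in these spaces, depend on $\mu$ only through its lower bound and its local $W^{2,\infty}$ norm.
\end{lemma}

\begin{proof}
Difference quotients give $u\in H^2_{\rm loc}$ and $p\in H^1_{\rm loc}$. The momentum equation is the first identity below, and taking its divergence gives the second:
\begin{equation}\label{red}
\Delta u=2\mu^{-1}(\nabla p-\D u\,\nabla\mu),\qquad \Delta p=\nabla^2\mu:\D u+\nabla\mu\cdot\Delta u .
\end{equation}
This proves \eqref{ineq}. The $L^q$ theory for $\Delta$ now gives $w\in W^{2,q}_{\rm loc}$ for all $q<\infty$. Schauder estimates for the first identity give the assertion on $u$.
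\end{proof}

By \eqref{ineq}, the norms of $w$ in $H^2$ and $C^{1,1/2}$ on compact subsets of $O$ are bounded by $\|w\|_O$. So the solutions in $L^2(O)$ form a closed subspace. Also, for $s\le1$,
\begin{equation}\label{int}
|w(x)|+s|\nabla w(x)|\le Cs^{-n/2}\|w\|_{B(x,s)} .
\end{equation}

Let $g$ be a smooth metric conformal to the Euclidean one. A smooth function $\varphi$ is a \emph{Carleman weight} at a point if there $\nabla_g\varphi\ne0$ and
\[
\Hess_g\varphi(e,e)+\Hess_g\varphi(e',e')>0\qquad\text{for }e=\nabla_g\varphi/|\nabla_g\varphi|\text{ and all unit }e'\perp e .
\]
This is H\"ormander's condition for $\Delta_g$, which is a positive multiple of $\Delta$ up to first order terms. Under it, the point has a neighbourhood $O$ such that
\begin{equation}\label{carl}
\tau^3\|e^{\tau\varphi}v\|_O^2+\tau\|e^{\tau\varphi}\nabla v\|_O^2\le C\|e^{\tau\varphi}\Delta v\|_O^2
\end{equation}
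for all large $\tau$ and all $v\in H^2$ compactly supported in $O$; see \cite[\S8.3]{Hor} and \cite{LL}. We use the two standard consequences of \eqref{carl} for solutions of \eqref{ineq}. The first is unique continuation from open sets. The second is propagation of smallness: if $X'$ is open and connected, $X\subset X'$ is open and nonempty, and $X_0\Subset X'$, then
\begin{equation}\label{two}
\|w\|_{X_0}\le C\|w\|_X^{\alpha}\|w\|_{X'}^{1-\alpha}
\end{equation}
for some $\alpha\in(0,1)$. We also need a version with an explicit exponent.

\begin{lemma}\label{expo}
Let \eqref{carl} hold in $O$, let $X\subset X'\subset O$ be open, and let $a>0$, $b>\varepsilon>0$. Suppose that $\chi\in C_c^\infty(X')$ satisfies
\[
\supp\nabla\chi\subset\big(X\cap\{\varphi<a\}\big)\cup\{\varphi<-b\}.
\]
If $\chi=1$ and $\varphi>-\varepsilon$ on an open set $X_0$, then \eqref{two} holds with $\alpha=(b-\varepsilon)/(a+b)$.
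\end{lemma}

\begin{proof}
Apply \eqref{carl} to $\chi w$, absorb the first order terms, and use interior estimates on $\supp\nabla\chi$. For large $\tau$ this gives
\[
\|w\|_{X_0}\le C\big(e^{\tau(a+\varepsilon)}\|w\|_X+e^{-\tau(b-\varepsilon)}\|w\|_{X'}\big).
\]
With a larger $C$ it holds for all $\tau\ge0$. Choose $e^{\tau(a+b)}=\|w\|_{X'}/\|w\|_X$.
\end{proof}

\subsection{A family of negatively curved metrics}
Put $\psi(x)=|x|^2-1$ and $g_\lambda=e^{2\lambda\psi}dx^2$ for $\lambda\ge1$. This metric is complete on $\R^n$. Its sectional curvature on a plane $\Pi$ is $-e^{-2\lambda\psi}(4\lambda+4\lambda^2|x_\Pi^\perp|^2)$, where $x_\Pi^\perp$ is the component of $x$ orthogonal to $\Pi$. By the Cartan--Hadamard theorem, its distance $d=d_\lambda(x,y)$ is smooth off the diagonal, with $|\nabla_xd|=|\nabla_yd|=1$.

Identify the tangent spaces at $x$ and $y$ by parallel transport along the geodesic joining them, and let $\perp$ denote the component normal to this geodesic. Suppose the curvature along it is at most $-\kappa<0$. The second variation formula gives
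\[
\Hess d\big((v,v'),(v,v')\big)\ge\int_0^d(|\dot J|^2+\kappa|J|^2),
\]
where $J$ is the Jacobi field with end values $v^\perp$ and $v'^\perp$. We have $|v^\perp-v'^\perp|^2\le d\int|\dot J|^2$, and the squared norm of each end value is at most $2d^{-1}\int|J|^2+2d\int|\dot J|^2$. Hence, with an absolute constant $c$,
\begin{equation}\label{hess}
\Hess d\big((v,v'),(v,v')\big)\ge\frac cd\,|v^\perp-v'^\perp|^2+c\min\Big(\kappa d,\frac1d\Big)\big(|v^\perp|^2+|v'^\perp|^2\big).
\end{equation}

\section{Some key lemmas}

\subsection{Dirichlet Green's functions on an enlarged domain}
Near a point of $\Gamma$ write $\Omega=\{x_n<\gamma_0(x')\}$ with $\gamma_0$ Lipschitz. Take a small smooth function $\eta\ge0$, $\eta\not\equiv0$, with compact support so small that the graph of $\gamma_0$ over it lies in $\Gamma$. Replacing $\gamma_0$ by $\gamma_0+\eta$ gives a Lipschitz domain $\tO\supset\Omega$. Put $U_0=\tO\setminus\overline\Omega$, and fix $\omega\in C_c^\infty(U_0)$ with $\int\omega=1$.

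Let $\mu$ be a viscosity on $\tO$ and let $F=(f,h)\in H^{-1}(\tO)^n\times L^2(\tO)$. By Korn's inequality and the inf-sup condition \cite{GR}, there is a unique $w=(u,p)\in H^1_0(\tO)^n\times L^2(\tO)$ with
\[
L_\mu w=\Big(f,\ h-\omega\int h\Big),\qquad\int\omega p=0 .
\]
We write $w=S_\mu F$. The operator $S_\mu$ is bounded. It is also symmetric, because for a second pair $w'=S_\mu F'$
\[
\langle F,w'\rangle=\int_{\tO}\big(\mu\D u:\D u'-p\dive u'-p'\dive u\big).
\]

\begin{lemma}\label{green}
Let $\mu$ be regular near $x_0\in\tO\setminus U_0$. There is a ball $N$ centred at $x_0$ such that, off the diagonal of $N\times N$, the operator $S_\mu$ has an $(n+1)\times(n+1)$ kernel $G_\mu(x,y)$. Its columns are $\mu$-solutions in $x$, its rows are $\mu$-solutions in $y$, and
\begin{equation}\label{Gbound}
|G_\mu|+r|\nabla G_\mu|\le Cr^{-n+3/4}.
\end{equation}
\end{lemma}

\begin{proof}
Take concentric balls $N\Subset N'\Subset N''\Subset\tO\setminus\supp\omega$ with $\mu\in W^{2,\infty}(N'')$. Let $B_1,B_2\subset N'$ be disjoint balls of radius $s$. We claim that
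\begin{equation}\label{block}
\|S_\mu F\|_{B_1}\le Cs^{3/4}\|F\|_{B_2}\qquad\text{if $F\in L^2$ vanishes outside }B_2 .
\end{equation}
The Sobolev and H\"older inequalities give $\|v\|_{B_i}\le Cs^{3/4}\|v\|_{H^1_0}$. By duality, $\|F\|_{H^{-1}}\le Cs^{3/4}\|F\|_{B_2}$. This proves \eqref{block} for $F=(f,0)$, and for the velocity when $F=(0,h)$.

For the remaining pressure, solve $-\Delta\phi=h$ in $H^1_0(N'')$. Put $\Phi=\chi\phi$, where $\chi\in C_c^\infty(N'')$ equals $1$ on $N'$. A direct computation gives
\[
(\nabla\Phi,\mu\Delta\Phi)=S_\mu(f',h+h'),\qquad f'=\Delta\Phi\,\nabla\mu-\nabla^2\Phi\,\nabla\mu,\qquad h'=-2\nabla\chi\cdot\nabla\phi-\phi\Delta\chi .
\]
One integration by parts shows that $\|f'\|_{H^{-1}}+\|h'\|_{L^2}\le C\|\phi\|_{H^1}\le Cs^{3/4}\|h\|_{B_2}$. Since $\Delta\Phi=0$ in $B_1$, the pressure of $S_\mu(0,h)$ equals that of $-S_\mu(f',h')$ there. This proves \eqref{block}.

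As $S_\mu F$ is a $\mu$-solution in $B_1$, it follows from \eqref{int} and \eqref{block} that there is a kernel with $\|G_\mu(x,\cdot)\|_{B_2}\le Cs^{-n/2+3/4}$ for $x$ in the inner half of $B_1$. Symmetry gives $G_\mu(x,y)=G_\mu(y,x)^\top$. So the rows are solutions in $y$, and a second use of \eqref{int} with $s$ comparable to $r$ gives \eqref{Gbound}.
\end{proof}

\begin{definition}
Let $U$ be open with $U_0\subset U\subset\tO$. Two viscosities $\mu_1,\mu_2$ on $\tO$ \emph{match on $U$} if $\mu_1=\mu_2$ a.e.\ in $U$ and $S_{\mu_1}F=S_{\mu_2}F$ in $U$ for all $F\in C_c^\infty(U)^{n+1}$.
\end{definition}

Matching passes to the union of a chain of open sets. By Zorn's lemma, every matching set is contained in a maximal one.

\begin{lemma}\label{match}
Let $\mu_1,\mu_2$ match on $U$.
\begin{itemize}
\item[(a)] If both are replaced on $U$ by one and the same viscosity, the new pair matches on $U$.
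\item[(b)] If $\mu_1=\mu_2$ is regular in a connected open set $O\subset\tO$ that meets $U$, then they match on $U\cup O$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write the new viscosities as $\mu_j+m$, with $m=0$ outside $U$. For $F\in C_c^\infty(U)^{n+1}$ put $w_1=(u_1,p_1)=S_{\mu_1+m}F$. Then $w_1=S_{\mu_1}\widetilde F$ with $\widetilde F=F+(\dive(m\D u_1),0)$. This source is a limit in $H^{-1}\times L^2$ of elements of $C_c^\infty(U)^{n+1}$. Hence $w_2=S_{\mu_2}\widetilde F$ equals $w_1$ in $U$. So $m\D u_1=m\D u_2$, which means that $w_2=S_{\mu_2+m}F$.

(b) For every $F$, the difference $S_{\mu_1}F-S_{\mu_2}F$ is a $\mu_1$-solution in $O$. If it vanishes in $U$, it therefore vanishes in $U\cup O$. This applies to $F$ supported in $U$. By symmetry of $S_{\mu_j}$, it then applies to $F$ supported in $O$. A partition of unity completes the proof.
\end{proof}

\subsection{Continuation of mixed kernels}
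In the rest of this section, $x_0$ is a point of the unit sphere and $N$ is a ball of radius less than $1$ centred at $x_0$. The set $Q\subset\{\psi\le0\}$ is a closed ball that meets the unit sphere exactly at $x_0$. For $j=1,2$, a \emph{$j$-solution} on an open subset of $N$ is a $\mu_j$-solution composed with a fixed conformal diffeomorphism, where $\mu_j$ is regular near the image of $\overline N$. Such a composition again satisfies \eqref{ineq}, so the estimates that we derived from \eqref{ineq} remain available.

A \emph{mixed kernel} on an open subset of $N\times N$ is a matrix function $K\in L^2_{\rm loc}$ whose columns are $1$-solutions in $x$ and whose rows are $2$-solutions in $y$. By interior estimates in each variable, $K\in C^1\cap H^2_{\rm loc}$ and
\begin{equation}\label{mixed}
|\Delta_xK|+|\Delta_yK|\le C|\nabla K| .
\end{equation}
Unique continuation holds on connected slices, where $x$ or $y$ is fixed, and on connected open subsets of the product. Limits of mixed kernels in $L^2_{\rm loc}$ are mixed kernels.

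\begin{lemma}\label{cross}
Let $X,X_0\subset X'\subset N$ and $Y,Y_0\subset Y'\subset N$ be nonempty open sets, with $X'$ and $Y'$ connected. Suppose \eqref{two} holds for $1$-solutions on $(X_0,X,X')$ with exponent $\alpha$, and for $2$-solutions on $(Y_0,Y,Y')$ with exponent $\beta$, where $\alpha+\beta>1$. If $K$ is a square integrable mixed kernel on $(X'\times Y)\cup(X\times Y')$, then there is a mixed kernel on $X_0\times Y_0$ that equals $K$ wherever both are defined.
\end{lemma}

\begin{proof}
Let $H$ be the Hilbert space of $1$-solutions in $L^2(X')$. The restriction $\iota:H\to L^2(X)$ is an injective contraction. For $k\ge0$ let $E_k$ be the spectral projection of $\iota^*\iota$ for the interval $(e^{-2k-2},e^{-2k}]$, and put $\Pi_k=(\iota^*\iota)^{-1}E_k\iota^*$. Then $\Pi_k\iota=E_k$ and $\|\Pi_k\|\le e^{k+1}$, and the $\iota\Pi_k$ are mutually orthogonal projections.

Apply $\Pi_k$ in the variable $x$ to $K|_{X\times Y'}$. This gives a mixed kernel $K_k$ on $X'\times Y'$, equal to $E_kK$ for $y\in Y$. Therefore
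\[
\|K_k\|_{X'\times Y}+\|K_k\|_{X\times Y'}\le C,\qquad\|K_k\|_{X\times Y}\le Ce^{-k},\qquad\|K_k\|_{X'\times Y'}\le Ce^k .
\]
Use \eqref{two} in $y$, and H\"older's inequality in $x$, to get
\[
\|K_k\|_{X\times Y_0}\le Ce^{-k\beta},\qquad\|K_k\|_{X'\times Y_0}\le Ce^{k(1-\beta)}.
\]
Then \eqref{two} in $x$ gives $\|K_k\|_{X_0\times Y_0}\le Ce^{k(1-\alpha-\beta)}$. So $\sum_kK_k$ converges on $X_0\times Y_0$. On $X'\times Y$ the series converges to $K$, since $\sum E_k=I$. On $X\times Y'$ it converges by orthogonality, and its sum is $K$ by unique continuation from $X\times Y$.
\end{proof}

\begin{lemma}\label{lewy}
Fix $\lambda\ge1$, and let $P=(x_1,y_1)\in N\times N$ with $c_1=d_\lambda(P)>0$. A mixed kernel $K$ defined in the part $\{d_\lambda>c_1\}$ of a neighbourhood of $P$ agrees, near $P$, with a mixed kernel defined in a full neighbourhood of $P$.
\end{lemma}

\begin{proof}
Use normal coordinates $\xi=(\xi_1,\xi')$ at $x_1$ and $\eta=(\eta_1,\eta')$ at $y_1$, with the first axes along $\nabla_xd$ and $\nabla_yd$. By \eqref{hess} there is $\kappa>0$ such that
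\[
d-c_1\ge\xi_1+\eta_1+5\kappa(|\xi'|^2+|\eta'|^2)-C(|\xi|^3+|\eta|^3).
\]
Put $\phi(\xi)=\xi_1+\kappa(4|\xi'|^2-\xi_1^2)$. Then $d-c_1>\phi(\xi)+\phi(\eta)$ in a punctured neighbourhood of $P$. The function
\[
\varphi(\xi)=\phi(\xi)-\kappa|\xi|^2=\xi_1+\kappa(3|\xi'|^2-2\xi_1^2)
\]
is a Carleman weight at $x_1$. For small $\ell$ put $s=\kappa\ell^2/16$. In the local coordinates $(\phi,\xi')$ define
\[
X'=\{-s<\phi<2s,\ |\xi'|<\ell\},\qquad X=X'\cap\{\phi>s\},
\]
and define $Y',Y$ in the same way near $y_1$. The closures of $X'\times Y$ and $X\times Y'$ lie in $\{d>c_1\}$.

We have $\varphi<\phi$ except at $\xi=0$. By compactness there is $\gamma\in(0,s/2)$ such that, in $X'$,
\[
\phi\le s+2\gamma\ \Longrightarrow\ \varphi<s-\gamma,\qquad\quad\phi\le-s+2\gamma\ \Longrightarrow\ \varphi<-s-\gamma .
\]
Also $\varphi\le-2s$ where $|\xi'|\ge\ell/2$. Choose $\chi\in C_c^\infty(X'\cap\{\phi<s+2\gamma\})$ equal to $1$ near $\{-s+2\gamma\le\phi\le s+\gamma,\ |\xi'|\le\ell/2\}$. Lemma \ref{expo} applies with $a=s-\gamma$, $b=s+\gamma$ and $\varepsilon=\gamma/2$. It gives \eqref{two} with $\alpha>1/2$ on a neighbourhood $X_0$ of the segment $\{\xi'=0,\ 0\le\phi\le s+\gamma\}$. The same holds in $y$, on a set $Y_0$.

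Lemma \ref{cross} now yields a mixed kernel on $X_0\times Y_0$ that equals $K$ on $X_0\times(Y_0\cap Y)$. The segment $\{\xi=0,\ \eta'=0,\ 0<\phi(\eta)\le s+\gamma\}$ lies in $\{d>c_1\}$ and joins this set to points arbitrarily close to $P$. Since $\{d>c_1\}$ is locally connected at $P$, unique continuation finishes the proof.
\end{proof}

\begin{lemma}\label{extend}
Let $K$ be a mixed kernel on $\cO_0=\{(x,y)\in N\times N:x\ne y\}\setminus(Q\times Q)$ which is bounded on $\cO_0\cap\{r>s\}$ for each $s>0$. Then there is a ball $N_1$ centred at $x_0$ such that $K$ extends to a mixed kernel on $\{(x,y)\in N_1\times N_1:x\ne y\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: one point near $x_0$, the other far from it.}
The function $\psi$ is a Carleman weight at $x_0$ for the Euclidean metric. Choose $R$ so small that $B(x_0,4R)\Subset N$ and \eqref{carl} holds there with $\varphi=\psi$. Put
\[
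X'=\{R/2<|x-x_0|<4R\},\qquad X_0=\{R<|x-x_0|<3R\},\qquad Y'=B(x_0,R/4),
\]
and $X=X'\setminus Q$, $Y=Y'\setminus Q$. Then \eqref{two} holds on $(X_0,X,X')$ with some $\alpha>0$.

Fix $b>0$ with $Q\cap\{\psi\ge-b\}\subset Y'$. For any $a>0$ there is $\chi\in C_c^\infty(Y'\cap\{\psi<a\})$ equal to $1$ near this compact set. By Lemma \ref{expo} with $a$ and $\varepsilon$ small, \eqref{two} holds on $(Y_0,Y,Y')$ with an exponent $\beta>1-\alpha$, for some ball $Y_0=B(x_0,2\delta)$. We apply Lemma \ref{cross}, and then apply it again with the variables exchanged. This extends $K$ to
\[
\cO_1=\cO_0\cup(X_0\times Y_0)\cup(Y_0\times X_0).
\]

\emph{Step 2: sweeping.}
Choose $b'\in(0,1)$ with $Q\setminus B(x_0,\delta)\subset\{\psi\le-b'\}$. Fix $\lambda\ge1$. The $g_\lambda$-diameter of the ball $\{\psi\le-b'\}$ is at most $c_0:=2e^{-\lambda b'}$. Hence
\begin{equation}\label{one}
x,y\in Q,\quad d(x,y)>c_0\quad\Longrightarrow\quad x\in B(x_0,\delta)\ \text{ or }\ y\in B(x_0,\delta).
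\end{equation}
Put $\cN=B(x_0,2R)\times B(x_0,2R)$. By \eqref{one}, $\pa\cN\cap\{d>c_0\}\subset\cO_1$.

Consider all extensions of $K$ from $\cO_1$ to sets $\cO_1\cup(\cN\cap\{d>c_1\})$ with $c_1\ge c_0$. For large $c_1$ there is nothing to extend, and Zorn's lemma gives a maximal pair $(c_1,K^*)$. We show that $c_1=c_0$.

Suppose $c_1>c_0$. The set $Z=(\overline\cN\cap\{d=c_1\})\setminus\cO_1$ is a compact subset of $\cN\cap(Q\times Q)$. For $P=(x_1,y_1)\in Z$, Lemma \ref{lewy} gives a mixed kernel $K_P$ on a product $V_1\times V_2\subset\cN$ of disjoint balls about $x_1$ and $y_1$, equal to $K^*$ where $d>c_1$. By \eqref{one} we may take $V_1\subset Y_0$ or $V_2\subset Y_0$. Then every $(x,y)\in\cO_1\cap(V_1\times V_2)$ lies on a slice $\{x\}\times V_2$ or $V_1\times\{y\}$ that is contained in $\cO_1$. For $(x,y)$ near $P$ both slices meet $\{d>c_1\}$, because $\nabla_xd\ne0$ and $\nabla_yd\ne0$. Unique continuation on the slice gives $K_P(x,y)=K^*(x,y)$. So on some ball $\mathcal V_P$ centred at $P$, the kernels $K_P$ and $K^*$ agree wherever both are defined.

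Shrink these balls by a factor of three. If two of the shrunken balls meet, then $\mathcal V_P\cap\mathcal V_{P'}$ contains $P$ or $P'$. This convex set therefore meets $\{d>c_1\}$, and $K_P=K_{P'}$ on it. Thus $K^*$ extends to an open set containing $\cO_1$ and $\overline\cN\cap\{d\ge c_1\}$. By compactness this contradicts maximality.

\emph{Step 3: the limit $\lambda\to\infty$.}
Choose $N_1=B(x_0,\delta_1)$ with $\delta_1<R$ and $\psi>-b'/2$ on $B(x_0,2\delta_1)$. For $x,y\in N_1$ we have $d_\lambda(x,y)\ge e^{-\lambda b'/2}\min(r,\delta_1)$. Given $s>0$, Step 2 with $\lambda$ large therefore extends $K$ to $(N_1\times N_1)\cap\{r>s\}$. For small $s$, each slice $N_1\setminus\overline{B(y,s)}$ is connected and is not contained in $Q$. So these extensions are unique, and they agree with one another.
\end{proof}

\subsection{A two-point Carleman estimate}
Lemma \ref{extend} gives no bound near the diagonal. The next estimate supplies one. Its weight vanishes near the diagonal, so it requires no information there.

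\begin{lemma}\label{twopoint}
There are $C$ and $\lambda_*$, depending only on $n$, with the following property. Let $\lambda\ge\lambda_*$ and $d_0>0$, and put $W=d\,(d-d_0)_+^n$ with $d=d_\lambda(x,y)$. If $v$ is in $H^2_{\rm loc}$ off the diagonal and vanishes outside a compact subset of $(N\times N)\cap\{r<\lambda^{-3}\}$, then
\begin{equation}\label{tp}
\lambda\iint W\big(|\nabla v|^2+r^{-2}v^2\big)\,dx\,dy\le C\iint W\big(|\Delta_xv|^2+|\Delta_yv|^2\big)\,dx\,dy .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $v$ is smooth and vanishes near the diagonal. Put $\rho=e^{-\lambda\psi(x)}$. For $r<\lambda^{-3}$ we have $e^{\lambda\psi}=\rho^{-1}(1+O(\lambda^{-2}))$ on $B(x,2r)$. So the geodesic from $x$ to $y$ stays in this ball, and
\begin{equation}\label{dr}
\rho d=r(1+O(\lambda^{-2})).
\end{equation}
The curvature along the geodesic lies between $-C\lambda^2\rho^2$ and $-\lambda\rho^2$. In Steps 1 and 2 all norms, derivatives and volumes are those of $g=g_\lambda$, and $k$ is a smooth function with the same support as $v$. The Hessian comparison theorem gives
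\begin{equation}\label{lap}
0\le\Delta_g^xd-\frac{n-1}d\le C\lambda^2\rho^2d,\qquad 0\le\Delta_g^yd-\frac{n-1}d\le C\lambda^2\rho^2d .
\end{equation}

\emph{Step 1: derivatives normal to the geodesic.}
Put $\vartheta(t)=(t-d_0)_+^n$ and $\Phi=\int_0^d\vartheta(t)\,dt$. Then $W=d\,\vartheta(d)$ and $\vartheta'(t)\ge\vartheta(t)/t$. Write $\nabla^*k=(\nabla_xk,-\nabla_yk)$ and $\Box=\dive\nabla^*=\Delta_g^x-\Delta_g^y$. The reflection in the second factor is parallel for the product metric. So multiplying $\Box k$ by $\langle\nabla^*\Phi,\nabla k\rangle$ and integrating by parts gives
\begin{equation}\label{mor}
\iint\Hess\Phi(\nabla^*k,\nabla^*k)=-\iint\Box k\,\langle\nabla^*\Phi,\nabla k\rangle+\frac12\iint\Box\Phi\,\langle\nabla^*k,\nabla k\rangle .
\end{equation}
Let $a=\nabla_xk$ and $b=\nabla_yk$, identified by parallel transport, and let $e$ be the unit tangent of the geodesic. Then $\nabla_xd=-e$ and $\nabla_yd=e$, so that
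\[
\langle\nabla^*\Phi,\nabla k\rangle=-\vartheta\langle e,a+b\rangle,\qquad\langle\nabla^*k,\nabla k\rangle=\langle a+b,a-b\rangle,\qquad\Box\Phi=\vartheta\,\Box d .
\]
By \eqref{lap}, the right side of \eqref{mor} is at most $C\iint\vartheta|a+b|\,(|\Box k|+\lambda^2\rho^2d|\nabla k|)$. By \eqref{hess} with $\kappa=\lambda\rho^2\le d^{-2}$,
\begin{align*}
\Hess\Phi(\nabla^*k,\nabla^*k)&=\vartheta'\langle e,a+b\rangle^2+\vartheta\Hess d\big((a,-b),(a,-b)\big)\\
&\ge c\,\frac\vartheta d\,|a+b|^2+c\lambda\rho^2W\big(|a^\perp|^2+|b^\perp|^2\big).
\end{align*}
Cauchy's inequality absorbs the factor $|a+b|$. Since $\lambda^4\rho^2d^2\le C\lambda^{-2}$, we obtain
\begin{equation}\label{ang}
\lambda\iint W\rho^2\big(|a^\perp|^2+|b^\perp|^2\big)\le C\iint W|\Box k|^2+C\lambda^{-2}\iint W\rho^2|\nabla k|^2 .
\end{equation}

\emph{Step 2: derivatives along the geodesic.}
Fix $y$, and write $\pa k=\langle\nabla_xd,\nabla_xk\rangle$. Put $H=\int_0^dt\vartheta(t)\,dt$. As $\vartheta(t)/t^n$ is nondecreasing, $H\le dW/(n+2)$. By \eqref{lap}, $H\Delta_g^xd\le\frac n{n+2}W$ for large $\lambda$. Integration by parts in $x$ gives
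\begin{align*}
\int H\,\pa k\,\Delta_g^xk&=\int\Big(\tfrac12(W+H\Delta_g^xd)|a|^2-W(\pa k)^2-H\Hess_xd(a,a)\Big)\\
&\le\int W|a^\perp|^2-\frac1{n+2}\int W(\pa k)^2 .
\end{align*}
Hence
\begin{equation}\label{rad}
\int W(\pa k)^2\le C\int W\big(|a^\perp|^2+d^2|\Delta_g^xk|^2\big).
\end{equation}
Next, $\dive_x(\vartheta\nabla_xd)\ge\vartheta/d$. Multiplying by $k^2$ and integrating gives the Hardy inequality
\begin{equation}\label{hardy}
\int Wd^{-2}k^2\le4\int W(\pa k)^2 .
\end{equation}
Multiply \eqref{rad} and \eqref{hardy} by $\lambda e^{-2\lambda\psi(y)}$, which is comparable to $\lambda\rho^2$, and integrate in $y$. Do the same with $x$ and $y$ exchanged. Now use $\lambda\rho^2d^2\le1$ and \eqref{ang}, and absorb the last term of \eqref{ang}. The result is
\begin{equation}\label{geo}
\lambda\iint W\rho^2\big(|\nabla k|^2+d^{-2}k^2\big)\le C\iint W\big(|\Delta_g^xk|^2+|\Delta_g^yk|^2\big).
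\end{equation}

\emph{Step 3: return to the Euclidean metric.}
Take $k=mv$ with $m=e^{-(n-2)\lambda(\psi(x)+\psi(y))/2}$. Then
\[
\Delta_g^xk=e^{-2\lambda\psi(x)}m\big(\Delta_xv+O(\lambda^2)v\big),
\]
and likewise in $y$. Because $\lambda r\le1$, the quantity $|\nabla k|_g^2+d^{-2}k^2$ is comparable to $\rho^2m^2(|\nabla v|^2+r^{-2}v^2)$. The product of $\rho^4m^2$ with the volume density $e^{n\lambda(\psi(x)+\psi(y))}$ is comparable to $1$. So \eqref{geo} gives \eqref{tp} with the extra term $C\lambda^4\iint Wv^2$ on the right. This term is absorbed, since $\lambda^4\le\lambda^{-2}r^{-2}$.
\end{proof}

\begin{lemma}\label{order}
Let $K$ be a mixed kernel on $\{(x,y)\in N_1\times N_1:x\ne y\}$, where $N_1\subset N$ is a ball centred at $x_0$. Suppose that $|K|+r|\nabla K|\le Cr^{-n+3/4}$ for $x\notin Q$. Then there are a neighbourhood $N_2$ of $x_0$, a number $r_0>0$ and a sequence $s_j\to0$ such that
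\begin{equation}\label{ord}
\int_{N_2}\int_{s_j<|x-y|<r_0}r^{n-1}|K|^2\,dy\,dx\le s_j^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $b>0$ with $Q\cap\{\psi\ge-b\}\subset N_1$, and put $\delta=b/(16(n+1))$. Choose $\chi\in C_c^\infty(N_1\cap\{\psi<\delta\})$ equal to $1$ near $Q\cap\{\psi\ge-b\}$. Let $r_0$ be less than the distance from $\supp\chi$ to $\pa N_1$. For $0<t\le b$ and $s>0$ define the finite quantity
\[
I(t,s)=1+\int_{\supp\chi\cap\{\psi>-t\}}\int_{s<|x-y|<r_0}r^{n+1}\big(|\nabla K|^2+r^{-2}|K|^2\big)\,dy\,dx .
\]
For $x\notin Q$ the integrand is $O(r^{-n+1/2})$, so these $x$ contribute at most a constant independent of $s$. We claim that for large $\lambda$ and $1/\lambda\le\sigma<t\le b$,
\begin{equation}\label{rec}
I(t-\sigma,e^{-\lambda\sigma})\le C\lambda^{12}e^{(n+1)\lambda(t-\sigma+\delta)}I(t,\lambda^{-4}).
\end{equation}

Let $\theta$ be smooth, with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$. Put
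\[
\zeta(x,y)=\chi(x)\,\theta\big(\lambda(\psi(x)+t)\big)\,\theta(2-4\lambda^3r),\qquad d_0=6\lambda^{-4}e^{-\lambda t},
\]
and apply Lemma \ref{twopoint} to the entries of $v=\zeta K$. By \eqref{mixed},
\[
|\Delta_xv|+|\Delta_yv|\le C|\nabla v|+C\lambda^6(|\nabla K|+|K|)\mathbf 1_{\supp\nabla\zeta}.
\]
The first term is absorbed when $\lambda$ is large.

Consider a point of $\supp\nabla\zeta$ at which $W\ne0$. If the first factor of $\zeta$ varies there, then $x\notin Q$. If the second varies, then $d\le6e^{-\lambda t}r$ by \eqref{dr}, so $r>\lambda^{-4}$. If the third varies, then $r\ge\lambda^{-3}/4>\lambda^{-4}$. Moreover $W\le Ce^{(n+1)\lambda\delta}r^{n+1}$ on $\supp\zeta$. Therefore
\begin{equation}\label{rec2}
\iint W\big(|\nabla v|^2+r^{-2}|v|^2\big)\le C\lambda^{12}e^{(n+1)\lambda\delta}I(t,\lambda^{-4}).
\end{equation}
Now consider the region of integration of $I(t-\sigma,e^{-\lambda\sigma})$. Its part with $x\notin Q$ or $r\ge\lambda^{-3}/4$ contributes at most $CI(t,\lambda^{-4})$. Near each remaining point $v=K$, and
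\[
d\ge\tfrac12e^{\lambda(\sigma-t)}r\ge\tfrac12e^{-\lambda t}\ge2d_0 .
\]
So $W\ge ce^{(n+1)\lambda(\sigma-t)}r^{n+1}$ there, and \eqref{rec2} gives \eqref{rec}.

We iterate \eqref{rec}. Put $\lambda_{j+1}=\lambda_j^2$ and $\sigma_j=8\lambda_j^{-1}\log\lambda_j$, with $\lambda_0$ so large that $\sum\sigma_j\le b/2$. Put $t_0=b$ and $t_{j+1}=t_j-\sigma_j$. Since $e^{-\lambda_j\sigma_j}=\lambda_{j+1}^{-4}$,
\[
\log I(t_{j+1},\lambda_{j+1}^{-4})\le C\lambda_j+\log I(t_j,\lambda_j^{-4}).
\]
Hence $\log I(b/2,\lambda_j^{-4})=O(\lambda_{j-1})=o(\lambda_j)$. Apply \eqref{rec} once more, with $\lambda=\lambda_j$, $t=b/2$ and $\sigma=b/2-\delta$, and put $s_j=e^{-\lambda_j\sigma}$. Then for large $j$
\[
\log I(\delta,s_j)\le\big(b/8+o(1)\big)\lambda_j\le\sigma\lambda_j/2 .
\]
This is \eqref{ord}, for any neighbourhood $N_2$ of $x_0$ on which $\chi=1$ and $\psi>-\delta$.
\end{proof}

\section{Proof of Theorem \ref{main}}

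Extend the two admissible viscosities by $1$ to $U_0$. We show that they match on $U_0$, and then enlarge the matching set, first through regular regions and then across interfaces. The proof is divided into six claims. Claims 2 to 5 are stated for arbitrary viscosities on $\tO$, since they will also be applied to modified ones.

\claim1 \emph{If $\mathcal C^\Gamma_{\mu_1}=\mathcal C^\Gamma_{\mu_2}$, then $\mu_1$ and $\mu_2$ match on $U_0$.}

Let $F\in C_c^\infty(U_0)^{n+1}$ and $w_1=S_{\mu_1}F$. The trace on $\pa\Omega$ of any field in $H^1_0(\tO)^n$ is supported in $\Gamma$. So there is a $\mu_2$-solution $w_2$ in $\Omega$ with the same Cauchy data as $w_1|_\Omega$. The pair equal to $w_2$ in $\Omega$ and to $w_1$ in $U_0$ lies in $H^1_0(\tO)^n\times L^2(\tO)$. By equality of the tractions on $\Gamma$, it satisfies the equations that define $S_{\mu_2}F$. Thus $S_{\mu_2}F=w_1$ in $U_0$.

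\claim2 \emph{Let $\mu_1,\mu_2$ match on $U$ and be regular near $x_0\in\tO\setminus U$. If $U$ contains an open ball $B_*$ with $x_0\in\pa B_*$, then $\mu_1=\mu_2$ near $x_0$.}

\emph{Step 1: the mixed kernel.}
For $x\ne y$ near $x_0$ put
\[
K(x,y)=G_{\mu_1}(x,y)\quad\text{if }y\in B_*,\qquad K(x,y)=G_{\mu_2}(x,y)\quad\text{if }x\in B_* .
\]
The two definitions agree on $B_*\times B_*$. Since $\mu_1=\mu_2$ in $B_*$, the columns of $K$ are $\mu_1$-solutions in $x$ and its rows are $\mu_2$-solutions in $y$.

Let $z$ be the midpoint between $x_0$ and the centre of $B_*$. The inversion $x\mapsto|x_0-z|(x-z)/|x-z|^2$ maps the complement of $B_*$, together with $\infty$, onto a closed ball $Q$. This ball lies in the closed unit ball and meets the unit sphere only at the image of $x_0$. In the new coordinates Lemmas \ref{extend} and \ref{order} apply, by \eqref{Gbound}.

We return to the original coordinates, using that the inversion is bi-Lipschitz near $x_0$. Then $K$ extends to all pairs $x\ne y$ near $x_0$. After multiplying the $s_j$ by a constant, \eqref{ord} gives a ball $N$ centred at $x_0$ such that
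\[
\int_N s_j^n\int_{s_j<|x-y|<2s_j}|K|^2\,dy\,dx\le Cs_j^{1/2}\longrightarrow0 .
\]
By Fatou's lemma, almost every $x\in N$ satisfies
\begin{equation}\label{good}
\liminf_{j\to\infty}\ s_j^n\int_{s_j<|x-y|<2s_j}|K(x,y)|^2\,dy=0 .
\end{equation}

\emph{Step 2: transfer of solutions.}
For a $\mu_2$-solution $w=(u,p)$ in an open set $O\subset N$ define
\[
\T w(x)=\int K(x,y)\,L_{\mu_2}(\theta w)(y)\,dy,
\]
where $\theta\in C_c^\infty(O)$ equals $1$ near $x$. The integrand is supported in $\supp\nabla\theta$. The value does not depend on $\theta$, because $L_{\mu_2}$ is symmetric and annihilates the rows of $K(x,\cdot)$ away from $x$. So $\T$ commutes with restriction, and $\T w$ is a $\mu_1$-solution in $O$.

For $x\in B_*$ we have $\T w(x)=S_{\mu_2}L_{\mu_2}(\theta w)(x)=w(x)$. If $w$ is rigid, then $\T w-w$ is a $\mu_1$-solution in $N$ that vanishes in $N\cap B_*$. Hence $\T w=w$ for rigid $w$.

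Let $x$ satisfy \eqref{good}, and suppose that $u$, $\nabla u$ and $p$ vanish at $x$. Take $\theta(y)=\theta_0((y-x)/s_j)$, where $\theta_0\in C_c^\infty(B(0,2))$ equals $1$ on $B(0,1)$. Since $u\in C^2$ and $p\in C^1$, on $\supp\nabla\theta$ we have
\[
|L_{\mu_2}(\theta w)|\le C\big(s_j^{-2}|u|+s_j^{-1}|\nabla u|+s_j^{-1}|p|\big)\le C .
\]
The Cauchy--Schwarz inequality and \eqref{good} give $\T w(x)=0$. By subtracting a rigid pair we conclude that, for almost every $x\in N$ and every $\mu_2$-solution near $x$,
\begin{equation}\label{jet}
\D u(x)=0\quad\Longrightarrow\quad\T w(x)=w(x).
\end{equation}

\emph{Step 3: solutions with prescribed jets.}
Fix any point of $N$ and translate it to $0$. Let $\mathcal P$ be the space of divergence-free polynomial fields of degree at most two. Each $V\in\mathcal P$ is the velocity of a solution with constant viscosity $\mu_2(0)$ and pressure $\frac12\mu_2(0)\Delta V\cdot x$.

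Let $(V_s,P_s)$ solve the Stokes system in $B(0,1)$ with viscosity $\mu_2(sx)$, boundary value $V$ and $\int P_s=0$. The energy estimate gives $V_s\to V$ in $H^1$ as $s\to0$. By the uniform bounds of Lemma \ref{reg}, the convergence also holds in $C^2_{\rm loc}$. The pair $(sV_s(x/s),P_s(x/s))$ is a $\mu_2$-solution near $0$. Let $V$ run through a basis of $\mathcal P$ and take $s$ small. It follows that every element of $\mathcal P$ is the second order Taylor polynomial at $0$ of the velocity of a local $\mu_2$-solution.

\emph{Step 4: $\T$ preserves velocities.}
By Step 3 there are local solutions whose strains form a basis of the trace-free symmetric matrices at each point near $0$. Define a tensor $A_{ikl}(x)$, symmetric and trace-free in $(k,l)$, by requiring that
\begin{equation}\label{tensor}
\text{the velocity of }\T w-w\text{ has components }\sum_{k,l}A_{ikl}\,\pa_ku_l
\end{equation}
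for these solutions. It is of class $C^1$ by Lemma \ref{reg}. By \eqref{jet} and linearity, \eqref{tensor} holds for every $\mu_2$-solution near $0$, at first almost everywhere and then everywhere by continuity.

The field in \eqref{tensor} is divergence free. Take $u$ with Taylor polynomial $a(\xi\cdot x)^2$, where $a\perp\xi$, and evaluate the divergence at $0$. This gives $\sum A_{ikl}(0)\xi_i\xi_ka_l=0$. So the quadratic vector field $\sum_{i,k}A_{ikl}(0)\xi_i\xi_k$ is parallel to $\xi$, and therefore equals $(q\cdot\xi)\xi_l$ for a constant vector $q$. The tensor $A_{ikl}(0)-q_i\delta_{kl}$ is then antisymmetric in $(i,k)$ and symmetric in $(k,l)$, so it vanishes. Taking the trace in $(k,l)$ gives $q=0$, and hence $A(0)=0$. The point $0$ was arbitrary, so $\T w$ and $w$ have the same velocity.

\emph{Step 5: equality of the viscosities.}
Put $\kappa=\mu_1/\mu_2$. By Step 4, the velocity $u$ of a local $\mu_2$-solution is also the velocity of a $\mu_1$-solution. Thus, for divergence-free test fields $\phi$,
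\[
\int(\kappa-\kappa(0))\,\mu_2\,\D u:\D\phi=0 .
\]
Apply this to the solutions of Step 3, rescale to $B(0,1)$, divide by $s$ and let $s\to0$. With $\beta=\nabla\kappa(0)$ we find that $\dive((\beta\cdot x)\D V)$ is a gradient for every $V\in\mathcal P$. For $V=a(\beta\cdot x)^2$, with $a$ a unit vector orthogonal to $\beta$, this field is $2|\beta|^2(\beta\cdot x)a$. It is a gradient only if $\beta=0$. So $\kappa$ is constant in $N$, and it equals $1$ in $N\cap B_*$. This proves Claim 2.

\claim3 \emph{Let $\mu_1,\mu_2$ match on $U$ and be regular in a connected open set $O\subset\tO$ that meets $U$. Then they match on $U\cup O$.}

We may enlarge $U$ to a maximal matching set. If $O\not\subset U$, take a point of $U$ very close to a point of $O\cap\pa U$. The largest open ball about it that is contained in $U$ touches $\pa U$ at some $x_0\in O$. By Claim 2 and Lemma \ref{match}(b), a neighbourhood of $x_0$ can be added to $U$. This contradicts maximality.

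\claim4 \emph{Let $\mu_1,\mu_2$ match on $U$. Let $O\subset\tO$ be a connected open set that meets $U$, in which $\mu_1$ is regular and $\mu_2-\mu_1$ does not change sign. Then there is no ball $B\Subset O$ on which $|\mu_2-\mu_1|$ has a positive lower bound.}

Suppose that $B$ is such a ball. It is disjoint from $U$. For $f\in C_c^\infty(U)^n$ let $u_j$ be the velocity of $S_{\mu_j}(f,0)$. Since $\int f\cdot u_1=\int f\cdot u_2$,
\[
\int\mu_1|\D u_1|^2=\int\mu_2|\D u_2|^2=\int\mu_1\D u_1:\D u_2=\int\mu_2\D u_1:\D u_2 .
\]
The Cauchy--Schwarz inequality, applied to the last two integrals, gives
\[
\int\frac{\mu_1}{\mu_2}(\mu_2-\mu_1)|\D u_1|^2\le0\le\int(\mu_2-\mu_1)|\D u_1|^2 .
\]
For either sign of $\mu_2-\mu_1$ in $O$, one of these inequalities yields
\begin{equation}\label{mono}
\|\D u_1\|_B\le C\|\D u_1\|_{\tO\setminus O}\qquad\text{for all }f\in C_c^\infty(U)^n .
\end{equation}

Take a ball $B'$ with $B\Subset B'\Subset O$, and a $\mu_1$-solution in $B'$ whose velocity $\phi$ has boundary values that are not those of a rigid motion. By unique continuation, $\D\phi\not\equiv0$ in $B$. By \eqref{mono} and the Hahn--Banach theorem, there is a symmetric matrix field $M\in L^2(\tO)$ with
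\[
M=\D\phi\ \text{ in }B,\qquad M=0\ \text{ in }O\setminus B,\qquad\int M:\D u_1=0\ \text{ for all }f .
\]
Put $(v,q)=S_{\mu_1}(-\dive M,0)$. The symmetry of $S_{\mu_1}$ gives $v=0$ in $U$. The set $O\setminus\overline B$ is connected and meets $U$, and $(v,q)$ is a $\mu_1$-solution in it. By unique continuation, $v=0$ and $q$ is constant there. Subtract this constant from $q$, and test the equation with $\phi$ times a cutoff that is supported in $B'$ and equals $1$ near $\overline B$. We obtain
\[
\int_B|\D\phi|^2=\int_B\mu_1\D v:\D\phi .
\]
The right side is zero, because $v|_{B'}$ is a compactly supported divergence-free test field for the equation satisfied by $\phi$. This is a contradiction.

\claim5 \emph{Let $\mu_1,\mu_2$ match on $U$. Let $O\subset\tO$ be a coordinate cylinder divided by a Lipschitz graph $\Sigma$ into two connected open sides $O^\pm$, with $O^+\subset U$. Suppose that $\mu_j=m_j$ in $O^-$, where $m_j\in W^{2,\infty}(\R^n)$ has a positive lower bound in $O$. Then $\mu_1,\mu_2$ match on $U\cup O$.}

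By Lemma \ref{match}(a) we may replace both viscosities by $m_1$ in $O^+$. Then $\mu_1$ is regular in $O$, and there $\mu_2-\mu_1=h\mathbf 1_{O^-}$ with $h=m_2-m_1$.

If $h\ne0$ at a point of $\Sigma$, a small ball about that point contradicts Claim 4. So $h=0$ on $\Sigma$. Suppose next that $\nabla h\ne0$ at a point of $\Sigma$. Near it, $\{h=0\}$ is a $C^1$ hypersurface containing $\Sigma$, and by invariance of domain the two coincide locally. Then $h$ has a strict sign in the part of $O^-$ that lies in a small cylinder about the point. This again contradicts Claim 4.

Thus $h$ and $\nabla h$ vanish on $\Sigma$, and $h\mathbf 1_{O^-}\in W^{2,\infty}(O)$. Both modified viscosities are therefore regular in $O$, and by Claim 3 they match on $U\cup O$. Another use of Lemma \ref{match}(a) restores the original values in $O^+$.

\claim6 \emph{Under the hypotheses of Theorem \ref{main}, $\mu_1=\mu_2$ almost everywhere.}

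By Claim 1 there is a maximal matching set $U\supset U_0$. Let $\Sigma_1,\dots,\Sigma_m$ be the boundaries of all the cells of both partitions, and put $\Sigma=\bigcup\Sigma_k$. Let $E_{kl}$ be the boundary of $\Sigma_k\cap\Sigma_l$ relative to $\Sigma_k$, and put $E=\bigcup E_{kl}$. Near a point of $\Sigma\setminus E$, all the $\Sigma_k$ through that point coincide. So $\Sigma$ is a single Lipschitz graph there.

Each $E_{kl}$ is closed and nowhere dense in $\Sigma_k$. In a small cylinder about one of its points, the two sides of $\Sigma_k$ are joined through a point of $\Sigma_k\setminus E_{kl}$. Hence removing $E_{kl}$ from a connected open set leaves it connected. Removing these sets one at a time shows that $\tO\setminus E$ is connected.

Let $x\in\overline U\cap(\tO\setminus E)$. If $x\notin\Sigma$, both viscosities are regular in a ball about $x$, and $x\in U$ by Claim 3 and maximality. If $x\in\Sigma$, take a small cylinder about $x$ that is divided by $\Sigma$ into two sides. Each side lies in $U_0$ or in a single cell of each partition. The open set $U$ meets one side, and so contains it by Claim 3. Claim 5 then gives $x\in U$.

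Thus $U\setminus E$ is nonempty, open and closed in $\tO\setminus E$, and so $U\supset\tO\setminus E$. Since $E$ has measure zero, Theorem \ref{main} follows. \hfill$\square$

\begin{proof}[Proof of Corollary \ref{NS}]
For the Navier--Stokes system, the pairing that defines the traction contains the additional term $\int_\Omega(u\cdot\nabla)u\cdot\phi$. We linearize at zero, as in \cite{LW}. Let $(u_1,p_1)$ solve \eqref{stokes} for $\mu_1$, with boundary value $f$ supported in $\Gamma$. For small $\varepsilon>0$, the contraction principle gives Navier--Stokes solutions $\varepsilon(u_1^\varepsilon,p_1^\varepsilon)$ for $\mu_1$ with boundary value $\varepsilon f$, such that $(u_1^\varepsilon,p_1^\varepsilon)\to(u_1,p_1)$ in $H^1\times L^2$.

Let $\varepsilon(u_2^\varepsilon,p_2^\varepsilon)$ be a Navier--Stokes solution for $\mu_2$ with the same Cauchy data. For a divergence-free field, $\int_\Omega(u\cdot\nabla)u\cdot u=\frac12\int_{\pa\Omega}|u|^2u\cdot\nu$ depends only on the boundary value. Pairing the two tractions with $f$ therefore gives
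\[
\int_\Omega\mu_2|\D u_2^\varepsilon|^2=\int_\Omega\mu_1|\D u_1^\varepsilon|^2 .
\]
By Korn's inequality $u_2^\varepsilon$ is bounded in $H^1$. By the equation, $p_2^\varepsilon$ is bounded in $L^2$ modulo constants. Its mean is bounded too, as one sees by pairing the traction with boundary data of nonzero flux supported in $\Gamma$. A weak limit solves \eqref{stokes} for $\mu_2$ and has the same Cauchy data as $(u_1,p_1)$. By symmetry the Stokes data sets coincide, and Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Cal} A.~P. Calder\'on, \emph{On an inverse boundary value problem}, in Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980, pp.~65--73.

\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Determining Schr\"odinger potentials on Riemannian manifolds}, arXiv:2609.18711.

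\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math., 57 (2004), pp.~987--1014.

\bibitem{Geb} B. Gebauer, \emph{Localized potentials in electrical impedance tomography}, Inverse Probl. Imaging, 2 (2008), pp.~251--269.

\bibitem{GR} V. Girault and P.-A. Raviart, \emph{Finite Element Methods for Navier--Stokes Equations}, Springer, Berlin, 1986.

\bibitem{HU} B. Harrach and M. Ullrich, \emph{Monotonicity-based shape reconstruction in electrical impedance tomography}, SIAM J. Math. Anal., 45 (2013), pp.~3382--3403.

\bibitem{HLW} H. Heck, X. Li and J.-N. Wang, \emph{Identification of viscosity in an incompressible fluid}, Indiana Univ. Math. J., 56 (2007), pp.~2489--2510.

\bibitem{Hor} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, Berlin, 1963.

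\bibitem{IUY} O.~Yu. Imanuvilov, G. Uhlmann and M. Yamamoto, \emph{The Calder\'on problem with partial data in two dimensions}, J. Amer. Math. Soc., 23 (2010), pp.~655--691.

\bibitem{IY} O.~Yu. Imanuvilov and M. Yamamoto, \emph{Global uniqueness in inverse boundary value problems for the Navier--Stokes equations and Lam\'e system in two dimensions}, Inverse Problems, 31 (2015), 035004.

\bibitem{Isa} V. Isakov, \emph{On uniqueness of recovery of a discontinuous conductivity coefficient}, Comm. Pure Appl. Math., 41 (1988), pp.~865--877.

\bibitem{JRQY} Y. Jia, H. Ren, F. Qu and J. Yang, \emph{Simultaneous reconstruction of multiple unknowns in Stokes--Darcy system from partial boundary data}, arXiv:2607.00677.

\bibitem{JWWY} Y. Jia, C. Wu, H. Wu and J. Yang, \emph{Recovering discontinuous viscosity coefficients for inverse Stokes problems by boundary measurements}, arXiv:2511.18812.

\bibitem{KSU} C.~E. Kenig, J. Sj\"ostrand and G. Uhlmann, \emph{The Calder\'on problem with partial data}, Ann. of Math., 165 (2007), pp.~567--591.

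\bibitem{LUW} R.-Y. Lai, G. Uhlmann and J.-N. Wang, \emph{Inverse boundary value problem for the Stokes and the Navier--Stokes equations in the plane}, Arch. Ration. Mech. Anal., 215 (2015), pp.~811--829.

\bibitem{LL} J. Le Rousseau and G. Lebeau, \emph{On Carleman estimates for elliptic and parabolic operators. Applications to unique continuation and control of parabolic equations}, ESAIM Control Optim. Calc. Var., 18 (2012), pp.~712--747.

\bibitem{LW} X. Li and J.-N. Wang, \emph{Determination of viscosity in the stationary Navier--Stokes equations}, J. Differential Equations, 242 (2007), pp.~24--39.

\bibitem{Liu} G. Liu, \emph{Determining the viscosity from the boundary information for incompressible fluid}, arXiv:2006.04310.

\bibitem{OAconn} OpenAI, \emph{Determination of a metric and a unitary connection from one boundary patch}, preprint, October 2026, \texttt{github.com/openai/math}.

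\bibitem{OAnon} OpenAI, \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OApatch} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PS} G.~P. Paternain and M. Salo, \emph{Carleman estimates for geodesic X-ray transforms}, arXiv:1805.02163.

\bibitem{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math., 125 (1987), pp.~153--169.

\bibitem{Zer} A. Zeriahi, \emph{Bases communes dans certains espaces de fonctions harmoniques et fonctions s\'epar\'ement harmoniques sur certains ensembles de $\mathbb C^n$}, Ann. Fac. Sci. Toulouse Math. (5), 4 (1982), pp.~75--102.

\end{thebibliography}
\end{document}
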